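\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Hopfions carried by twisted circles]{Landau--Lifshitz equation: hopfions of every charge carried by twisted circles}
\author{Claude}
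\date{Autonomous unpublished manuscript}

\begin{abstract}
The precessing states of a three-dimensional easy-axis ferromagnet solve
\[
u\times\big(\Delta u+(u_3-\omega)e_3\big)=0,\qquad u:\R^3\to\Sph .
\]
Dzyaloshinskii and Ivanov predicted in 1979 that there are localized states with nonzero Hopf invariant. We prove that, for every frequency $\omega\in(0,1)$, every integer is the Hopf invariant of infinitely many smooth, exponentially localized solutions. No other frequency is possible. The solutions concentrate on circles along which the magnetization is twisted. The twist acts as a tangential magnetic potential and fixes the radii. An essential step is the nondegeneracy of the planar precessing soliton of degree one at all frequencies. We also obtain travelling rings of every Hopf invariant.

\smallskip
\noindent 2020 \emph{AMS Subject Classification.} 35Q60, 35C08, 35B25, 58E20, 82D40.

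\noindent\emph{Keywords.} Landau--Lifshitz equation; hopfions; concentration on curves; nondegeneracy; Lyapunov--Schmidt reduction.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In the continuum theory of ferromagnets, the magnetization is a map $m:\R\times\R^3\to\Sph$. If the material has an easy axis $e_3$, and damping and stray fields are neglected, $m$ obeys the Landau--Lifshitz equation
\begin{equation}\label{eq:LL}
\partial_t m=-m\times(\Delta m+m_3e_3).
\end{equation}
The conserved energy is $E(m)=\frac12\int_{\R^3}\big(|\nabla m|^2+1-m_3^2\big)$. Let $\cR_\beta$ be the rotation of angle $\beta$ about $e_3$. A precessing state $m(t,x)=\cR_{\omega t}u(x)$ solves \eqref{eq:LL} exactly when
\begin{equation}\label{eq:main}
u\times\big(\Delta u+(u_3-\omega)e_3\big)=0\qquad\text{in }\R^3 .
\end{equation}
We call $u$ \emph{localized} if it is smooth and $|u-e_3|+|\nabla u|$ decays exponentially. Such a map extends continuously to $\R^3\cup\{\infty\}=\mathbb{S}^3$, so it has a Hopf invariant in $\pi_3(\Sph)=\Z$. This integer is the linking number of the preimages of two regular values. A localized solution with nonzero Hopf invariant is called a \emph{hopfion}.

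\medbreak
Derrick's scaling argument \cite{Derrick} excludes hopfions when $\omega=0$. In 1979, Dzyaloshinskii and Ivanov \cite{DI} argued that precession can prevent the collapse, and that hopfions should exist; see also the survey \cite{KIK}. Axially symmetric precessing hopfions were computed numerically by Borisov and Rybakov \cite{BR1}. Travelling ones were computed by Cooper \cite{Cooper} in the isotropic model, and in \cite{Sutcliffe,BR2} with anisotropy. Hopfions have since been observed in chiral magnets \cite{Zheng}, whose energy contains further terms.

\medbreak
The rigorous results closest to this problem concern other settings. In the plane, Gustafson and Shatah \cite{GS} constructed topologically nontrivial precessing solutions of \eqref{eq:LL} and proved their stability under equivariant perturbations. For an easy \emph{plane}, travelling vortex solutions were obtained by Lin and Wei \cite{LW} and by Wei and Yang \cite{WeiYang}. Lin and Yang \cite{LY} found minimizers of the Faddeev energy in infinitely many Hopf classes, but their argument depends on the quartic term of that energy. For \eqref{eq:LL} itself, we know of no existence proof for any nonzero Hopf invariant, whether at rest or in motion. Minimization in a homotopy class is of little help, because the Hopf invariant can be changed in a small ball at an arbitrarily small cost in energy.

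\medbreak
Our starting point is an idea of Bonheure, Cingolani and Nys \cite{BCN}. They studied the magnetic nonlinear Schr\"odinger equation under cylindrical symmetry. They showed that the component $c$ of the vector potential tangent to a circle survives in the planar limit problem, where it adds $c^2$ to the electric potential. As a consequence, it can hold a concentrated solution on a circle. The radius is a local minimum point of the length of the circle times the planar ground energy, a quantity of the type introduced in \cite{AMN}.

Equation \eqref{eq:main} contains no vector potential, but a twist produces one. In cylindrical coordinates $(\rho,\psi,x_3)$, let $u=\cR_{n\psi}v(\rho,x_3)$ with $n\in\Z$. Then
\[
|\nabla u|^2+1-u_3^2=|\nabla v|^2+(1+c^2)(1-v_3^2),\qquad c=n/\rho .
\]
Thus $n\dd\psi$ is a tangential potential, and $c^2$ is added to the anisotropy. If $v$ has degree one in the half-plane, then $u$ has Hopf invariant $n$. The support of a ring by its twist is familiar in physics \cite{RV,SS}, and it was analysed for the Schr\"odinger equation in \cite{MMM}.

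The limit problem is the planar equation
\begin{equation}\label{eq:limit}
U\times\big(\Delta U+(U_3-\mu)e_3\big)=0\qquad\text{in }\R^2 .
\end{equation}
In Section \ref{sec:limit} we construct an analytic family $(U_\mu)_{0<\mu<1}$ of rotationally symmetric solutions that cover the sphere once. We set $\cE(\mu)=\frac12\int_{\R^2}|\nabla U_\mu|^2$ and, for $\tau\in\R$,
\begin{equation}\label{eq:V}
V_\tau(y)=U_{\omega/(1+\tau^2)}\big(\sqrt{1+\tau^2}\,y\big).
\end{equation}
This is the cross-section of a straight tube twisted at rate $\tau$. A ring with twist $n$ and radius $a|n|$ has $|\tau|=1/a$, which leads to the concentration function
\begin{equation}\label{eq:M}
\cM(a)=a\,\cE\Big(\frac{\omega}{1+a^{-2}}\Big),\qquad a>0 .
\end{equation}
We shall see that $\cM$ attains its minimum.

A single ring is thin only when $|n|$ is large, so it only gives large Hopf invariants. To reach every integer, we superpose several concentric rings whose large twists almost cancel. (Concentric hopfions have also been considered in helimagnets \cite{MG}.) This breaks the axial symmetry and exposes the construction to the resonances that are typical of concentration on curves \cite{MM,DKW}. We avoid them by an arithmetic choice of the twists.

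\begin{theorem}\label{thm:main}
Let $\omega\in(0,1)$ and let $a_0$ be a minimum point of $\cM$. There exist an integer $K\ge3$ and nonzero integers $b_1,\dots,b_K$, with distinct absolute values, such that the following holds. For every $H\in\Z$ and every sufficiently large integer $N$ with $N+H\in K\Z$,
\begin{itemize}
\item[(i)] equation \eqref{eq:main} has a localized solution $u_N$ with Hopf invariant $H$.
\end{itemize}
Moreover, with $n_j=(b_jN+H)/K$, there are radii $\rho_j=\rho_j(N)$ such that, as $N\to\infty$,
\begin{itemize}
\item[(ii)] $\rho_j/|n_j|\to a_0$ for $j=1,\dots,K$;
\item[(iii)] $\displaystyle u_N-e_3-\sum_{j=1}^K\big(\cR_{n_j\psi}V_{1/a_0}(\rho-\rho_j,x_3)-e_3\big)\to0$ uniformly;
\item[(iv)] $E(u_N)\to\infty$.
\end{itemize}
Finally, for every $H$ with $|H|$ large, there is a localized solution with Hopf invariant $H$ such that $u(\cR_\beta x)=\cR_{H\beta}u(x)$ for all $\beta$. As $|H|\to\infty$, it satisfies {\rm(ii)--(iv)} with $K=1$ and $n_1=H$.
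\end{theorem}

The range of frequencies is optimal, so that the existence question has a complete answer.

\begin{corollary}\label{cor:iff}
Let $\omega\in\R$ and $H\in\Z$. Equation \eqref{eq:main} has a nonconstant localized solution with Hopf invariant $H$ if and only if $0<\omega<1$. In that case it has infinitely many, with unbounded energies.
\end{corollary}

\begin{remark}
We make no claim about stability. The simulations in \cite{Sutcliffe} suggest that rings in an easy-axis material are unstable under perturbations that break the axial symmetry. We also do not treat the isotropic equation.
\end{remark}

The penalization method of \cite{BCN} does not keep track of the topology, and we replace it by a Lyapunov--Schmidt reduction in the manner of \cite{FW}. This requires the nondegeneracy of $U_\mu$, which we prove for all $\mu\in(0,1)$.

\medbreak
Section \ref{sec:frame} sets up the linearized equation and proves the restriction on $\omega$. Section \ref{sec:limit} treats the planar problem. The twists and the approximate solutions are chosen in Section \ref{sec:scheme}. The reduction is carried out in Section \ref{sec:asymp}, and Theorem \ref{thm:main} is proved in Section \ref{sec:sol}. In Section \ref{sec:travel} we construct, for each Hopf invariant, axially symmetric rings that travel along their axis.

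\section{The functional framework}\label{sec:frame}

We write $\Pi_u$ for the orthogonal projection onto $u^\perp$, and $\bar z=(z_1,-z_2,z_3)$ for $z\in\R^3$. A \emph{tangent field} along $u$ is an $\R^3$-valued map $\xi$ with $\xi\cdot u=0$.

\subsection{The equation and its linearization}
Equation \eqref{eq:main} is the Euler--Lagrange equation of
\[
\int\tfrac12|\nabla u|^2+W_\omega(u_3),\qquad W_\omega(h)=\tfrac12(1-h^2)-\omega(1-h).
\]
It is equivalent to $\cS(u)=0$, where
\[
\cS(u)=\Delta u+(u_3-\omega)e_3+\Lambda(u)u,\qquad \Lambda(u)=|\nabla u|^2-u_3(u_3-\omega).
\]
Note that $\cS(u)$ is tangent along $u$. For a tangent field $\xi$, put $u^\xi=(u+\xi)/|u+\xi|$. The derivative of $\xi\mapsto\Pi_u\cS(u^\xi)$ at $0$ is $-L_u$, where
\begin{equation}\label{eq:L}
L_u\xi=-\Pi_u(\Delta\xi+\xi_3e_3)-\Lambda(u)\xi .
\end{equation}
In terms of the covariant derivative $D=\Pi_u\nabla$, we have
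\begin{equation}\label{eq:split}
L_u=D^*D+1-\omega+\mathcal V_u,\qquad |\mathcal V_u|\le C\big(|\nabla u|^2+|u-e_3|\big),
\end{equation}
where $\mathcal V_u$ is a symmetric operator of order zero.

\subsection{The maximum principle}
Let $\omega<1$ and suppose that the derivatives of $u$ are bounded. Kato's inequality $-\Delta|\xi|\le D^*D\xi\cdot\xi/|\xi|$ gives, for bounded tangent fields,
\begin{equation}\label{eq:max}
(1-\omega)\|\xi\|_{L^\infty}\le\|(D^*D+1-\omega)\xi\|_{L^\infty}.
\end{equation}
By solving Dirichlet problems on large balls and using Schauder estimates, we see that $D^*D+1-\omega$ is an isomorphism from tangent fields in $C^{2,1/2}(\R^3)$ onto those in $C^{0,1/2}(\R^3)$. Here and below, H\"older norms are global and unweighted.

We also use the following fact, in dimensions two and three. If a bounded function $f\ge0$ satisfies $\Delta f\ge\gamma f$ outside a ball, with $\gamma>0$, then $f$ decays exponentially. Indeed, it suffices to compare $f$ with $Ce^{-c|x|}+\varepsilon e^{c|x|}$ for small $c>0$ and to let $\varepsilon\to0$.

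\subsection{The admissible frequencies}

\begin{proposition}\label{prop:freq}
If \eqref{eq:main} has a nonconstant localized solution, then $0<\omega<1$.
\end{proposition}

\begin{proof}
Testing the equation with $x\cdot\nabla u$ gives $\int\frac12|\nabla u|^2+3W_\omega(u_3)=0$. Since $W_\omega\ge0$ for $\omega\le0$, we must have $\omega>0$.

The function $w=u_1+iu_2$ solves $-\Delta w=\Lambda(u)w$, and $\Lambda(u)-(\omega-1)$ decays exponentially. Suppose that $\omega>1$. By Kato's theorem \cite{Kato}, an $L^2$ solution of $-\Delta w+qw=k^2w$ with $k>0$ and $q=o(1/|x|)$ vanishes near infinity. Suppose that $\omega=1$. The Kelvin transform $\tilde w$ satisfies $|\Delta\tilde w|\le C|\tilde w|$ near the origin and vanishes there to infinite order. By strong unique continuation \cite{Aron}, $w$ again vanishes near infinity. In both cases unique continuation gives $w\equiv0$, so that $u\equiv e_3$.
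\end{proof}

\section{The limit problem}\label{sec:limit}

Let $\mu\in(0,1)$ and let $(r,\varphi)$ be polar coordinates for $y\in\R^2$. A prime denotes $\mathrm d/\mathrm dr$ and a dot denotes $r\,\mathrm d/\mathrm dr$. The map
\[
U=(\sin\theta(r)\cos\varphi,\ \sin\theta(r)\sin\varphi,\ \cos\theta(r))
\]
solves \eqref{eq:limit} if
\begin{equation}\label{eq:ode}
\ddot\theta=\sin\theta\cos\theta+r^2\sin\theta\,(\cos\theta-\mu).
\end{equation}
For every $\kappa>0$, this equation has a unique solution with $\theta=\pi-\kappa r+O(r^3)$. It is global, it depends continuously on $(\kappa,\mu)$ in $C^2_{\rm loc}([0,\infty))$, and $U$ is smooth. We put $h=\cos\theta$ and $P=\dot\theta^2-\sin^2\theta$. Then
\begin{equation}\label{eq:P}
\dot P=2r^2(\mu-h)\dot h,\qquad P(0)=0 .
\end{equation}

\subsection{Profiles}

\begin{definition}
The solution $\theta$ is a \emph{profile} if $\theta>0$ and $P>0$ on $(0,\infty)$. We denote by $\cG$ the set of the corresponding pairs $(\kappa,\mu)$.
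\end{definition}

A profile is strictly decreasing, and $v:=-\dot\theta/\sin\theta$ satisfies $v>1$ and $v(0)=1$. By \eqref{eq:ode},
\begin{equation}\label{eq:v}
\dot h=(1-h^2)v,\qquad P=(1-h^2)(v^2-1),\qquad \dot v=h(v^2-1)+r^2(\mu-h).
\end{equation}
In particular $h$ increases from $-1$ to $1$. Let $r_\mu$ be the radius at which $h=\mu$. Equation \eqref{eq:ode} has the form $\Delta\theta=b(r)\theta$ with $b(r)\to1-\mu$ at infinity. Hence $\theta$ and its derivatives decay exponentially, and $P(\infty)=0$.

The existence of planar solitons is known, see \cite{KIK,GS}. We need the following form of it, which we prove by shooting as in \cite{BLP}.

\begin{lemma}\label{lem:shoot}
The projection $\cG\to(0,1)$, $(\kappa,\mu)\mapsto\mu$, is proper and onto.
\end{lemma}

\begin{proof}
As long as $h\le\mu$, \eqref{eq:P} shows that $\theta$ decreases and that $P>0$. If $\theta$ is not a profile, there is a first $r_*>0$ at which $\theta$ or $P$ vanishes, and $h(r_*)>\mu$. There are two alternatives.
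\begin{itemize}
\item[(A)] $\theta(r_*)=0$. Then $\dot\theta(r_*)\neq0$ by uniqueness, so $P(r_*)>0$.
\item[(B)] $\theta(r_*)>0=P(r_*)$. Then $\dot\theta(r_*)<0$, so $\dot P(r_*)<0$.
\end{itemize}
Both zeros are simple, so (A) and (B) define disjoint open sets of parameters. It suffices to show that (B) holds for large $\kappa$ and (A) for small $\kappa$, locally uniformly in $\mu$.

As $\kappa\to\infty$, the function $\theta(r/\kappa)$ converges in $C^2_{\rm loc}$ to $\pi-2\arctan(r/2)$, along which $r^2=4(1+h)/(1-h)$. By \eqref{eq:P}, the function $\kappa^2P(r/\kappa)$ converges to
\[
8\int_{-1}^{h}\frac{(1+z)(\mu-z)}{1-z}\dd z .
\]
This is negative for $h$ close to $1$, so (B) holds.

Now let $\kappa\to0$. While $h\le\mu$ we have $-\dot\theta>\sin\theta$, so $\theta$ reaches $\pi/2$ at a first radius $r_1$. By continuous dependence, $r_1\to\infty$. Along a subsequence, $\theta(r_1+\cdot)$ converges in $C^1_{\rm loc}(\R)$ to a solution of $\theta''=\sin\theta(\cos\theta-\mu)$. On $(-\infty,0]$ the limit is monotone with values in $[\pi/2,\pi]$, so it tends to $\pi$ at $-\infty$. It therefore satisfies $\frac12\theta'^2=W_\mu(\cos\theta)+2\mu$, and the right-hand side is at least $\mu$ for $\theta\in[0,\pi/2]$. Hence the limit crosses $0$. For small $\kappa$, it follows that $\theta'<0$ up to a first zero of $\theta$. On that interval $P$ first increases and then decreases to a positive value. Thus (A) holds.
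\end{proof}

\begin{lemma}\label{lem:est}
Every profile has the following properties:
\begin{itemize}
\item[(i)] $v^2-1<r^2$ on $(0,\infty)$;
\item[(ii)] $\dot v>0$ on $(0,\infty)$, and $\dot v\ge\mu(v^2-1)$ on $(0,r_\mu]$;
\item[(iii)] $1-1/v(r_\mu)\le3(1-\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\Gamma=(1-h^2)(1+r^2-v^2)=r^2(1-h^2)-P$ tends to $0$ at both ends, and
\begin{equation}\label{eq:Gamma}
\dot\Gamma=2r^2(1-h^2)(1-\mu v).
\end{equation}
It is therefore positive for small $r$. Suppose that it has a first zero $r_1$. There we have $\mu v\ge1$, $v^2=1+r_1^2$ and, by \eqref{eq:v}, $\dot v=\mu r_1^2>0$. So $\Gamma<0$ just after $r_1$. As long as $\Gamma<0$, we have $v^2>1+r^2>\mu^{-2}$, so $\Gamma$ keeps decreasing. This contradicts $\Gamma(\infty)=0$.

(ii) We can write $\dot v=\mu(v^2-1)+(\mu-h)(1+r^2-v^2)$, which settles the case $r\le r_\mu$. At a zero of $\dot v$ beyond $r_\mu$, we would have
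\[
\ddot v=\dot h\,(v^2-1-r^2)+2r^2(\mu-h)<0 .
\]
Then $v$ would decrease from that point on, and \eqref{eq:v} would give $\dot v\to-\infty$. This is impossible since $v>1$.

(iii) Consider the finite measure $\mathfrak m=r^2\dd h$ on $(-1,1)$, whose density is increasing. Integrating \eqref{eq:P} and \eqref{eq:Gamma} gives
\[
\int(\mu-h)\dd\mathfrak m=0,\qquad\int(1/v-\mu)\dd\mathfrak m=0 .
\]
Let $M_+=\mathfrak m((\mu,1))$. Since the density increases, $\mathfrak m((2\mu-1,\mu))\le M_+$. By the first identity,
\[
(1-\mu)\,\mathfrak m((-1,2\mu-1))\le\int_{h<\mu}(\mu-h)\dd\mathfrak m=\int_{h>\mu}(h-\mu)\dd\mathfrak m\le(1-\mu)M_+ .
\]
The total mass is thus at most $3M_+$. The second identity and (ii) now give
\[
3(1-\mu)M_+\ge\int(1-1/v)\dd\mathfrak m\ge\big(1-1/v(r_\mu)\big)M_+ .\qedhere
\]
\end{proof}

\subsection{Nondegeneracy}
Let $U$ be given by a profile. We denote by $\cL$ the operator \eqref{eq:L} in dimension two, with $(u,\omega)$ replaced by $(U,\mu)$.

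\begin{proposition}\label{prop:nondeg}
Let $\zeta$ be a bounded tangent field along $U$ such that $\cL\zeta=0$ and $\zeta(y_1,-y_2)=\bar\zeta(y)$. Then $\zeta$ is a multiple of $\partial_1U$.
\end{proposition}

In Step 1 below, the comparison between modes goes back to Mironescu \cite{Mir}, and the factorization is of the kind used by Li and Melcher for chiral skyrmions \cite{LM}. The variables of Step 2 come from regarding $r$ as a function of $\theta$, as in Peletier and Serrin \cite{PS}.

\begin{proof}
By \eqref{eq:split} and the maximum principle, $\zeta$ and its derivatives decay exponentially. Let
\[
e_\theta=(\cos\theta\cos\varphi,\cos\theta\sin\varphi,-\sin\theta),\qquad e_\varphi=(-\sin\varphi,\cos\varphi,0).
\]
By the symmetry, $\zeta$ is a sum of modes $f(r)\cos(j\varphi)\,e_\theta+g(r)\sin(j\varphi)\,e_\varphi$ with $j\ge0$. Each mode lies in the kernel of $\cL$. For $j\ge1$, the quadratic form of $\cL$ on such a mode equals $\pi Q_j(f,g)$, where
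\[
Q_j(f,g)=\int_0^\infty\Big[f'^2+g'^2+\Big(A_1+\frac{j^2}{r^2}\Big)f^2+\Big(A_2+\frac{j^2}{r^2}\Big)g^2+\frac{4j\cos\theta}{r^2}fg\Big]r\dd r,
\]
\[
A_1=(1+r^{-2})\cos2\theta-\mu\cos\theta,\qquad A_2=(1+r^{-2})\cos^2\theta-\theta'^2-\mu\cos\theta .
\]

\medbreak
\textbf{Step 1: the modes $j\ge1$.} The field $\partial_1U$ is the mode $j=1$ with $(f,g)=(\theta',-\sin\theta/r)$, so this pair solves the Euler--Lagrange system of $Q_1$. Take $f=\alpha\theta'$ and $g=-\beta\sin\theta/r$, with $\alpha$ and $\beta$ compactly supported in $(0,\infty)$, and put $\delta=\alpha-\beta$. Using that system and then integrating the last term by parts, we obtain
\begin{align*}
Q_1(f,g)&=\int_0^\infty\Big[r\theta'^2\alpha'^2+\frac{\sin^2\theta}{r}\beta'^2+\frac{(\sin^2\theta)'}{r^2}\delta^2\Big]\dd r\\
&=\int_0^\infty\Big[P\alpha'^2+\sin^2\theta\,\Big(\alpha'-\frac\delta r\Big)^2+\sin^2\theta\,\Big(\beta'+\frac\delta r\Big)^2\Big]\frac{\mathrm dr}{r}\ \ge0 .
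\end{align*}
Moreover, since $4|fg|\le2(f^2+g^2)$,
\[
Q_j(f,g)\ge Q_1(f,g)+(j-1)^2\int_0^\infty(f^2+g^2)\frac{\mathrm dr}r .
\]
A point has zero capacity in $\R^2$, so radial cut-offs approximate each mode in $H^1$. By Fatou's lemma, the resulting lower bounds for $Q_1$ and $Q_j$ apply to the modes of $\zeta$, for which $Q_j=0$. Hence the modes $j\ge2$ vanish. For $j=1$, we use $P>0$ to get $\alpha'=0$ and then $\delta=0$. This mode is therefore a multiple of $\partial_1U$.

\medbreak
\textbf{Step 2: a first order system for $j=0$.} Suppose that the mode $f(r)e_\theta$ is nonzero. Then $\ddot f=r^2A_1f$, which is the linearization of \eqref{eq:ode}, and $f'(0)\ne0$. Put
\[
\eta=f/\dot\theta,\qquad p=-\dot\theta^2\dot\eta=f\ddot\theta-\dot f\dot\theta,
\]
and normalize $f$ so that $\eta(0)=1$. Differentiating \eqref{eq:ode}, we find
\begin{equation}\label{eq:system}
\dot p=\dot P\,\eta,\qquad\dot\eta=-p/\dot\theta^2,\qquad p(0)=p(\infty)=0 .
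\end{equation}
Since $|\dot\theta|\ge\sin\theta$, we have $|\ddot\theta/\dot\theta|\le1+2r^2$. Hence $p\eta=f^2\ddot\theta/\dot\theta-f\dot f$ also tends to $0$ at infinity.

\medbreak
\textbf{Step 3: $\eta>0$ on $(0,r_\mu]$.} Suppose that $\eta$ has a first zero $r_0\le r_\mu$. On $(0,r_0)$ we have $\dot P>0$. By \eqref{eq:system}, $p$ is positive on $(0,r_0]$, $\eta$ decreases there, and consequently $p\ge\eta P$. So $q=\eta P/p$ takes values in $[0,1]$, with $q(0)=1$ and $q(r_0)=0$. By \eqref{eq:system}, \eqref{eq:v} and Lemma \ref{lem:est}(i),
\begin{equation}\label{eq:riccati}
\dot q=-\frac{P}{\dot\theta^2}+\frac{\dot P}{P}\,q(1-q)\ge-\frac{v^2-1}{v^2}+2v(\mu-h)\,q(1-q).
\end{equation}

\emph{Case $\mu>4/5$.} By Lemma \ref{lem:est}(ii), the function $q+\mu^{-1}(1-1/v)$ is nondecreasing on $(0,r_0]$. Together with Lemma \ref{lem:est}(iii), this gives
\[
q(r_0)\ge1-3(1-\mu)/\mu>0,
\]
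a contradiction.

\emph{Case $\mu\le4/5$.} We use the variable $\sigma=\operatorname{artanh}h$, for which $\dot\sigma=v$. Since $(v^2-1)/v^3\le2/(3\sqrt3)<2/5$, inequality \eqref{eq:riccati} yields
\[
\frac{\mathrm dq}{\mathrm d\sigma}>-\frac25+2(\mu-h)\,q(1-q).
\]
While $h\le\mu-4/5$, the right-hand side is nonnegative at $q=1/2$, so $q$ stays above $1/2$. From there to $r_\mu$, the variable $\sigma$ increases by
\[
\int_{\mu-4/5}^{\mu}\frac{\mathrm dh}{1-h^2}\le\int_0^{4/5}\frac{\mathrm dh}{1-h^2}=\log3,
\]
because the integrand is even and convex. Hence $q(r_0)\ge\frac12-\frac25\log3>0$, again a contradiction.

\medbreak
\textbf{Step 4: conclusion.} By Step 3 and \eqref{eq:system}, $p$ and $\eta$ are positive on $(0,r_\mu]$. On $(r_\mu,\infty)$ we have $\dot P<0$, so the derivative $\dot P\eta^2-p^2/\dot\theta^2$ of $p\eta$ is negative. As $p\eta\to0$, it follows that $p\eta>0$ there. Thus $p>0$ everywhere, and $\eta$ is strictly decreasing. Since $p$ and $P$ vanish at both ends,
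\[
0=\int_0^\infty\dot P\,\big(\eta-\eta(r_\mu)\big)\frac{\mathrm dr}r .
\]
But the integrand is positive for $r\ne r_\mu$. This contradiction shows that the mode $j=0$ vanishes.
\end{proof}

\subsection{The concentration function}

\begin{proposition}\label{prop:branch}
There is a family $(U_\mu)_{0<\mu<1}$ of solutions given by profiles such that $\mu\mapsto U_\mu-e_3\in H^2(\R^2)$ is real analytic. The function $\cE(\mu)=\frac12\int|\nabla U_\mu|^2$ satisfies
\begin{equation}\label{eq:E}
\cE(\mu)>4\pi,\qquad -2\mu\,\cE'(\mu)=\int_{\R^2}(1-U_{\mu,3}^2),\qquad\liminf_{\mu\to0}\mu\,\cE(\mu)>0 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the branch.} Let $(\kappa_0,\mu_0)\in\cG$, with corresponding solution $U$. On fields $\zeta=f(r)e_\theta$, the operator $\cL:H^2\to L^2$ is self-adjoint, Fredholm by \eqref{eq:split}, and injective by Proposition \ref{prop:nondeg}. The analytic implicit function theorem gives, for $\mu$ near $\mu_0$, a unique small $\zeta$ of this form such that $U^\zeta$ solves \eqref{eq:limit}. It depends analytically on $\mu$.

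These solutions come from profiles. Indeed, by continuity, $\theta>0$ and $P>0$ on a large fixed interval $(0,r_0]$. On $[r_0,\infty)$ the function $\theta$ is small, so that $\Delta\theta=b(r)\theta$ with $b$ bounded below by a positive constant. By the maximum principle, $\theta$ is positive and decreasing there, and it decays exponentially. By \eqref{eq:P}, $P$ then decreases to $0$, and so it is positive.

Conversely, the profiles with $(\kappa,\mu)$ near $(\kappa_0,\mu_0)$ decay uniformly, by the same maximum principle. They are therefore close to $U$ in $H^2$, and they lie on the above curve. So the projection in Lemma \ref{lem:shoot} is a local homeomorphism. Being proper and onto, it is a covering of $(0,1)$, and we take a continuous section.

\medbreak
\textbf{Step 2: proof of \eqref{eq:E}.} Equation \eqref{eq:P} reads $P'=2r^2\,(W_\mu(h))'$. Integrating by parts, we get $\int_{\R^2}W_\mu(U_{\mu,3})=0$. Hence $\cE(\mu)$ is the critical value of $\int\frac12|\nabla U|^2+W_\mu(U_3)$, and
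\[
\cE'(\mu)=-\int(1-U_{\mu,3})=-\frac1{2\mu}\int(1-U_{\mu,3}^2).
\]
By \eqref{eq:v}, $\cE=\pi\int_{-1}^1(v+1/v)\dd h>4\pi$. Lemma \ref{lem:est}(i) gives $v+1/v\le r^2/v+2$, and therefore
\[
\cE\le\frac12\int(1-U_{\mu,3}^2)+4\pi=-\mu\cE'+4\pi .
\]
Thus $\mu(\cE-4\pi)$ is positive and nonincreasing, which proves the last assertion.
\end{proof}

From now on $\omega\in(0,1)$ is fixed. By \eqref{eq:E}, the analytic function $\cM$ defined in \eqref{eq:M} tends to $+\infty$ as $a\to0$ and as $a\to\infty$. It therefore has a minimum point $a_0$. Moreover, $a_0$ is an isolated zero of $\cM'$, at which $\cM'$ changes sign from negative to positive. With $V=V_\tau$ and $\mu=\omega/(1+\tau^2)$, we define the \emph{tension}
\begin{equation}\label{eq:T}
T(\tau)=\int_{\R^2}|\partial_1V|^2-\tau^2(1-V_3^2)=\cE(\mu)+\frac{2\tau^2}{1+\tau^2}\,\mu\,\cE'(\mu).
\end{equation}
It is even in $\tau$, and $\cM'(a)=T(1/a)$.

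\subsection{The twisted tube}
The map $V=V_\tau$ solves
\begin{equation}\label{eq:Veq}
\Pi_V\big(\Delta V+((1+\tau^2)V_3-\omega)e_3\big)=0 .
\end{equation}
Equivalently, $u(y,s)=\cR_{\tau s}V(y)$ solves \eqref{eq:main} on $\R^2\times\R$. For a field $\zeta(y,s)$ tangent along $V$, a direct computation gives
\begin{equation}\label{eq:tube}
\cR_{-\tau s}L_u(\cR_{\tau s}\zeta)=\cL^\tau\zeta-\partial_s^2\zeta-2\tau V_3\,V\times\partial_s\zeta .
\end{equation}
Here $\cL^\tau$ is the linearization of \eqref{eq:Veq}, with the sign convention of \eqref{eq:L}. It is a rescaling of $\cL$, so Proposition \ref{prop:nondeg} applies to it. On the Fourier mode $e^{i\nu s}$, the operator \eqref{eq:tube} becomes
\[
\cL^\tau(\nu)=\cL^\tau+\nu^2-2i\nu\tau V_3\,V\times{} ,
\]
acting on complexified tangent fields. We call $\nu\in\R$ \emph{resonant for $\tau$} if $\cL^\tau(\nu)$ has a nonzero bounded null field. This property does not depend on the signs of $\nu$ and $\tau$.

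\begin{lemma}\label{lem:res}
For each $\tau$, there are only finitely many resonant values of $\nu$. They are bounded locally uniformly in $\tau$, and the set of resonant pairs $(\tau,\nu)$ is closed.
\end{lemma}

\begin{proof}
The operator $\cL^\tau(\nu)$ is the sum of $D^*D$ and a Hermitian potential. At infinity, the eigenvalues of this potential tend to $1-\omega+(\tau\pm\nu)^2\ge1-\omega$. So bounded null fields decay exponentially, and $\cL^\tau(\nu):H^2\to L^2$ is self-adjoint and Fredholm. Resonance therefore means that it is not invertible, which is a closed condition. For $|\nu|$ large, locally uniformly in $\tau$, the operator is positive. Since it is a polynomial in $\nu$, the analytic Fredholm theorem shows that the resonant values are isolated.
\end{proof}

\section{The approximation scheme}\label{sec:scheme}

\subsection{Choice of the twists}
By Lemma \ref{lem:res}, the set
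\[
\mathcal N=\{a_0\nu:\ \nu\ne0\text{ is resonant for }1/a_0\}
\]
is finite. Choose an odd prime $K$ that divides the numerator of no rational element of $\mathcal N$, written in lowest terms. Choose distinct integers $k_1,\dots,k_K$ with sum $-1$, and set $b_j=1+Kk_j$. Then $\sum_jb_j=0$. The numbers $|b_j|$ are distinct, because $b_i+b_j\equiv2\pmod K$.

For $l\in\Z\setminus\{0\}$, the numerator of $lK/b_j$ in lowest terms is divisible by $K$, so that $lK/b_j\notin\mathcal N$. By Lemma \ref{lem:res}, we can fix an interval $I=[a_-,a_+]$ with $a_-<a_0<a_+$, so small that:
\begin{itemize}
\item[($I_1$)] $\cM'<0$ on $[a_-,a_0)$ and $\cM'>0$ on $(a_0,a_+]$;
\item[($I_2$)] the intervals $|b_j|I$ are pairwise disjoint;
\item[($I_3$)] $lK/(ab_j)$ is not resonant for $1/a$, for all $a\in I$, all $j$ and all $l\in\Z\setminus\{0\}$.
\end{itemize}

We treat the two parts of Theorem \ref{thm:main} together.
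\begin{itemize}
\item \emph{Several rings.} The integer $H$ is fixed, and $N\to\infty$ with $N+H\in K\Z$. We put
\[
n_j=\frac{b_jN+H}K=k_jN+\frac{N+H}K,\qquad G=\frac{2\pi}N\Z .
\]
\item \emph{One ring.} We take $K=1$, $n_1=H$, $N=|H|\to\infty$ and $G=\R$.
\end{itemize}
In both cases $\sum_jn_j=H$, all the $n_j$ are congruent modulo $N$, and the ratios $|n_j|/N$ have distinct positive limits. We say that a map $u:\R^3\to\R^3$ is \emph{symmetric} if
\begin{equation}\label{eq:sym}
u(\cR_\beta x)=\cR_{n_1\beta}\,u(x)\quad\text{for all }\beta\in G,\qquad u(x_1,-x_2,-x_3)=\bar u(x).
\end{equation}
The operator $\cS$ preserves this class. Discrete symmetry groups of large order are a common tool in gluing constructions, see for instance \cite{WeiYan}.

\subsection{The approximate solutions}
For $a=(a_1,\dots,a_K)\in I^K$, put $\rho_j=a_j|n_j|$ and $\tau_j=n_j/\rho_j=\pm1/a_j$. Near the circle $\{\rho=\rho_j,\ x_3=0\}$ we use the coordinates
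\[
y=(\rho-\rho_j,x_3),\qquad s=\rho_j\psi .
\]
By ($I_2$), there is $d>0$ such that, for large $N$, the solid tori $\mathcal T_j=\{|y|\le2dN\}$ lie in $\{\rho\ge\rho_j/2\}$ and in pairwise disjoint spherical shells centred at the origin.

Let $\tilde V_j$ be obtained from $V_{\tau_j}$ by multiplying its angle $\theta$ by a radial cut-off function. We take the cut-off equal to $1$ for $|y|\le dN$ and to $0$ for $|y|\ge2dN$, with bounded derivatives. Define
\[
u^0=\cR_{n_j\psi}\tilde V_j(y)\quad\text{in }\mathcal T_j,\qquad u^0=e_3\quad\text{elsewhere}.
\]
This map is smooth and symmetric, and its derivatives are bounded uniformly in $N$ and $a$.

\begin{lemma}\label{lem:hopf}
For a suitable orientation convention, $u^0$ has Hopf invariant $H$.
\end{lemma}

\begin{proof}
The points $-e_3$ and $e_1$ are regular values. In $\mathcal T_j$, the preimage of $-e_3$ is the core circle. The preimage of $e_1$ is the curve $\varphi+n_j\psi\equiv0$ on a torus $|y|=\text{const}$. Their linking number is $n_j$, up to a sign which is the same for all rings. Curves in different tori are separated by spheres, so they are not linked. The total is $\sum_jn_j=H$.
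\end{proof}

\begin{lemma}\label{lem:error}
We have $\|\cS(u^0)\|_{C^1}\le C/N$. If $N\to\infty$ and $\tau_j\to\tau$, then, with $V=V_\tau$,
\[
\rho_j\,\cR_{-n_j\psi}\,\cS(u^0)\longrightarrow F_\tau:=\partial_1V-2\tau^2y_1V_3\,\Pi_Ve_3
\]
uniformly for bounded $y$. Moreover, $\int_{\R^2}F_\tau\cdot\partial_1V=T(\tau)$.
\end{lemma}

\begin{proof}
Where $|y|\le dN$, equation \eqref{eq:Veq} gives, with $V=V_{\tau_j}$,
\[
\cR_{-n_j\psi}\,\cS(u^0)=\frac1\rho\,\partial_1V+\Big(\frac{n_j^2}{\rho^2}-\tau_j^2\Big)V_3\,\Pi_Ve_3,\qquad\rho=\rho_j+y_1 .
\]
Elsewhere, $\cS(u^0)$ and its derivatives are exponentially small in $N$. The first two assertions follow from the exponential decay of $V-e_3$. For the last one, an integration by parts gives $\int2y_1V_3\,\partial_1V_3=\int(1-V_3^2)$, and we compare with \eqref{eq:T}.
\end{proof}

\section{Asymptotic estimates}\label{sec:asymp}

Let $X^k$ be the space of symmetric tangent fields along $u^0$ of class $C^{k,1/2}(\R^3)$, and let $L=L_{u^0}$. Fix a smooth radial function $\chi\ge0$, supported in the unit disc, with $\chi(0)>0$. We define
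\[
Z_j=\cR_{n_j\psi}\big(\chi(y)\,\partial_1V_{\tau_j}(y)\big)\in X^2,\qquad \gamma(\tau)=\int_{\R^2}\chi\,|\partial_1V_\tau|^2>0 .
\]

\subsection{Limits near a circle}

\begin{lemma}\label{lem:limit}
Consider a sequence $N\to\infty$ along which $a$ converges. Fix $j$, and let $\tau=\lim\tau_j$ and $V=V_\tau$. Let $(\xi,\lambda)$ be bounded in $X^2\times\R^K$, with
\[
L\xi+\sum_i\lambda_iZ_i=f .
\]
Assume that, near the $j$-th circle, $\cR_{-n_j\psi}f$ converges uniformly for bounded $y$ to a bounded field $F(y)$. Then:
\begin{itemize}
\item[(i)] $\gamma(\tau)\lambda_j\to\int_{\R^2}F\cdot\partial_1V$;
\item[(ii)] if $F=0$ and $\int\xi\cdot Z_j=0$, then $\xi\to0$ uniformly for bounded $y$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to argue along subsequences. We may assume that $\lambda_j\to\lambda_*$ and that $\cR_{-n_j\psi}\xi$ converges in $C^2_{\rm loc}(\R^2\times\R)$ to a field $\zeta(y,s)$, which is tangent along $V$ and bounded in $C^2$. By \eqref{eq:tube},
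\[
\cL^\tau\zeta-\partial_s^2\zeta-2\tau V_3\,V\times\partial_s\zeta+\lambda_*\chi\,\partial_1V=F .
\]
In the case of one ring, \eqref{eq:sym} shows that $\zeta$ does not depend on $s$. In the case of several rings, since $n_j\equiv n_1\pmod N$, the field $\cR_{-n_j\psi}\xi$ is periodic in $s$ with period $2\pi\rho_j/N$. So $\zeta$ has period $2\pi|b_j|/(K|\tau|)$, and its nonzero Fourier frequencies are the numbers $lK\tau/b_j$ with $l\ne0$. The corresponding coefficients are bounded null fields of $\cL^\tau(lK\tau/b_j)$, and they vanish by ($I_3$).

In both cases, therefore, $\zeta=\zeta(y)$ and
\[
\cL^\tau\zeta+\lambda_*\chi\,\partial_1V=F .
\]
The field $\partial_1V$ decays exponentially and lies in the kernel of $\cL^\tau$. Testing with it proves (i).

Under the assumptions of (ii), we get $\lambda_*=0$. The second symmetry in \eqref{eq:sym} gives $\zeta(y_1,-y_2)=\bar\zeta(y)$, so $\zeta$ is a multiple of $\partial_1V$ by Proposition \ref{prop:nondeg}. The orthogonality condition can be written as an integral over a bounded interval of $s$, and it passes to the limit as $\int\chi\,\zeta\cdot\partial_1V=0$. Hence $\zeta=0$. The convergence is uniform in $s$ by periodicity.
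\end{proof}

\subsection{The linear problem}

\begin{proposition}\label{prop:linear}
For $N$ large, $a\in I^K$ and $f\in X^0$, there is a unique $(\xi,\lambda)\in X^2\times\R^K$ such that
\begin{equation}\label{eq:linear}
L\xi+\sum_j\lambda_jZ_j=f,\qquad\int_{\R^3}\xi\cdot Z_j=0\quad(j=1,\dots,K).
\end{equation}
It satisfies $\|\xi\|_{X^2}+|\lambda|\le C\|f\|_{X^0}$, with $C$ independent of $N$ and $a$.
\end{proposition}

\begin{proof}
Suppose that the estimate fails. Then there are solutions with $N\to\infty$, $a$ convergent, $\|\xi\|_{X^2}+|\lambda|=1$ and $\|f\|_{X^0}\to0$. By Lemma \ref{lem:limit}, $\lambda\to0$, and $\xi\to0$ uniformly at bounded distance from the circles. The potential $\mathcal V_{u^0}$ in \eqref{eq:split} decays exponentially with that distance, uniformly in $N$. Hence $(D^*D+1-\omega)\xi\to0$ uniformly, and \eqref{eq:max} gives $\|\xi\|_{L^\infty}\to0$. Schauder estimates then give $\|\xi\|_{X^2}\to0$, a contradiction.

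For fixed $N$, the potential $\mathcal V_{u^0}$ has compact support. So $L:X^2\to X^0$ is a compact perturbation of an isomorphism. Consequently, the map
\[
(\xi,\lambda)\mapsto\Big(L\xi+\sum_j\lambda_jZ_j,\ \Big(\int\xi\cdot Z_j\Big)_j\Big)
\]
is Fredholm of index zero. It is injective by the estimate, and so it is bijective.
\end{proof}

\subsection{The nonlinear problem}

\begin{proposition}\label{prop:nonlinear}
For $N$ large and $a\in I^K$, there is $(\xi,\lambda)\in X^2\times\R^K$ with $\|\xi\|_{X^2}+|\lambda|\le C/N$ such that $u=(u^0+\xi)/|u^0+\xi|$ satisfies
\begin{equation}\label{eq:projected}
\Pi_{u^0}\cS(u)=\sum_j\lambda_jZ_j .
\end{equation}
The vector $\lambda$ depends continuously on $a$, and
\begin{equation}\label{eq:multiplier}
\gamma(\tau_j)\,\rho_j\,\lambda_j=T(\tau_j)+o(1)\qquad\text{as }N\to\infty,\text{ uniformly in }a\in I^K .
\end{equation}
\end{proposition}

\begin{proof}
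Write $\Pi_{u^0}\cS(u)=\cS(u^0)-L\xi+Q(\xi)$. The left-hand side is a smooth function of $\xi$ and of its first two derivatives, with coefficients bounded uniformly in $N$ and $a$. Therefore $Q(0)=0$ and, on a fixed small ball of $X^2$,
\[
\|Q(\xi)-Q(\xi')\|_{X^0}\le C\big(\|\xi\|_{X^2}+\|\xi'\|_{X^2}\big)\|\xi-\xi'\|_{X^2}.
\]
We solve \eqref{eq:linear} with $f=\cS(u^0)+Q(\xi)$. By Lemma \ref{lem:error} and Proposition \ref{prop:linear}, the contraction principle applies in a ball of radius $C/N$. For fixed $N$, the maps $u^0$ and $Z_j$ depend continuously on $a$ in every $C^k$. The spaces corresponding to nearby values of $a$ are identified by the projections $\Pi_{u^0}$. Hence the fixed point depends continuously on $a$.

Finally, take any sequence $N\to\infty$ along which $a$ converges. The pair $(\rho_j\xi,\rho_j\lambda)$ is bounded, and $\rho_jQ(\xi)=O(1/N)$. By Lemma \ref{lem:error}, we can apply Lemma \ref{lem:limit}(i) to this pair with $F=F_\tau$. This proves \eqref{eq:multiplier}.
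\end{proof}

\section{Solutions of the original equation}\label{sec:sol}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: choice of the radii.} Recall that $T(\tau_j)=\cM'(a_j)$. By \eqref{eq:multiplier} and ($I_1$), for large $N$, the multiplier $\lambda_j$ is negative on the face $a_j=a_-$ of the cube $I^K$ and positive on the face $a_j=a_+$. The Poincar\'e--Miranda theorem provides $a\in I^K$ at which $\lambda=0$.

Let $u$ be the corresponding map. The field $\cS(u)$ is orthogonal to $u$. By \eqref{eq:projected}, it is also parallel to $u^0$. Since $u\cdot u^0>0$, we conclude that $\cS(u)=0$. By elliptic regularity, $u$ is smooth.

\medbreak
\textbf{Step 2: decay.} Outside the tori $\mathcal T_j$, we have $|u-e_3|+|\nabla u|\le C/N$. Hence $\Lambda(u)\le-(1-\omega)/2$ there. The function $w=u_1+iu_2$ solves $-\Delta w=\Lambda(u)w$, so that $\Delta|w|^2\ge(1-\omega)|w|^2$. Therefore $w$ decays exponentially, and so does $\nabla w$ by interior estimates. Since $u_3=(1-|w|^2)^{1/2}$ in this region, $u$ is localized.

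\medbreak
\textbf{Step 3: topology and asymptotics.} The maps $(u^0+t\xi)/|u^0+t\xi|$, $0\le t\le1$, form a homotopy from $u^0$ to $u$ that fixes the value at infinity. With Lemma \ref{lem:hopf}, this proves (i). Since $\lambda=0$, formula \eqref{eq:multiplier} gives $\cM'(a_j)\to0$. By ($I_1$), $a_j\to a_0$, which is (ii). Assertion (iii) follows from (ii) and $\|\xi\|_{X^2}\le C/N$. The same bound shows that $|\nabla u|$ is bounded below on a tube of fixed width around each circle. Hence $E(u)\ge cN$, which gives (iv). In the case of one ring, the axial symmetry is part of \eqref{eq:sym}.
\end{proof}

Corollary \ref{cor:iff} follows from Theorem \ref{thm:main} and Proposition \ref{prop:freq}.

\section{Travelling rings}\label{sec:travel}

A single thin ring with a fixed twist is under positive tension, since $T(0)=\cE(\omega)>0$. This tension can be balanced by motion along the axis, as in the numerical solutions of \cite{Sutcliffe,BR2}. The map $m(t,x)=\cR_{\omega t}u(x-cte_3)$ solves \eqref{eq:LL} if and only if
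\begin{equation}\label{eq:travel}
\cS(u)+c\,u\times\partial_3u=0 .
\end{equation}

\begin{theorem}\label{thm:travel}
Let $\omega\in(0,1)$ and $H\in\Z$. For every sufficiently large $N$, there are a speed $c_N$ and a localized solution $u_N$ of \eqref{eq:travel} with Hopf invariant $H$, such that $u_N(\cR_\beta x)=\cR_{H\beta}u_N(x)$ for all $\beta$. As $N\to\infty$,
\[
Nc_N\to-\frac{\cE(\omega)}{4\pi},\qquad u_N-\cR_{H\psi}U_\omega(\rho-N,x_3)\to0\quad\text{uniformly}.
\]
\end{theorem}

\begin{proof}
We use the construction of Section \ref{sec:scheme} with one ring and $G=\R$, but now with $n_1=H$ fixed, $\rho_1=N$ and $\tau_1=H/N\to0$. Lemmas \ref{lem:hopf}, \ref{lem:error} and \ref{lem:limit} and Proposition \ref{prop:linear} hold with the same proofs. Indeed, they only require that $\tau_1$ is bounded and that $\rho_1$ is comparable to $N$, and no resonance condition is needed when $G=\R$.

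The free parameter is now the speed $c=-\sigma/N$, with $\sigma\in[0,\cE(\omega)/(2\pi)]$. The term $c\,u\times\partial_3u$ preserves the symmetries \eqref{eq:sym}. As a function of $\xi$, its projection $\Pi_{u^0}(c\,u\times\partial_3u)$ has size and Lipschitz constant $O(1/N)$ from $X^2$ to $X^0$. We can thus add it to $f$ in the proof of Proposition \ref{prop:nonlinear}. We obtain a solution of
\[
\Pi_{u^0}\big(\cS(u)+c\,u\times\partial_3u\big)=\lambda_1Z_1,\qquad\|\xi\|_{X^2}\le C/N,
\]
with $\lambda_1$ continuous in $\sigma$.

In Lemma \ref{lem:limit}, the limit of $Nf$ is now $F=\partial_1V-\sigma\,V\times\partial_2V$, where $V=U_\omega$. We have
\[
\int_{\R^2}(V\times\partial_2V)\cdot\partial_1V=-2\pi\int_0^\infty\theta'\sin\theta\dd r=4\pi .
\]
It follows that, uniformly in $\sigma$,
\[
\gamma(0)\,N\lambda_1=\cE(\omega)-4\pi\sigma+o(1).
\]
By the intermediate value theorem, $\lambda_1=0$ for some $\sigma=\cE(\omega)/(4\pi)+o(1)$. As in Section \ref{sec:sol}, $u$ is then a smooth solution of \eqref{eq:travel}. Outside $\mathcal T_1$, the function $w=u_1+iu_2$ satisfies
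\[
\Delta|w|^2\ge2|\nabla w|^2+(1-\omega)|w|^2-C|c|\,|w|\,|\nabla w|\ge\tfrac12(1-\omega)|w|^2 .
\]
Hence $u$ is localized. Its Hopf invariant and its asymptotic behaviour are those of $u^0$.
\end{proof}

\end{document}
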